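\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\O{\Omega}
\def\p{\partial}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\Hn{\mathcal{H}^{n-1}}
\def\argmin{\mathop{\rm argmin}}
\def\avg{\mathop{\rm avg}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\begin{document}
\title[The Free Boundary in the Obstacle Problem of Kirchhoff Plates]
{Nondegeneracy, Finite Measure and Regularity of the Free Boundary in the Obstacle Problem of Kirchhoff Plates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the free boundary in the obstacle problem for the biharmonic operator in $\R^n$, $n\geq2$, when the load $f$ and the obstacle $\psi$ satisfy $f\leq\Delta^2\psi$. This includes the case of zero load and zero obstacle. Without any assumption on the coincidence set, we prove that the solution leaves the obstacle at least cubically and that the free boundary is rectifiable with locally finite $(n-1)$-dimensional measure. At almost every free boundary point, either the free boundary is locally a $C^{1,\alpha}$ hypersurface or the coincidence set is tangent to a hyperplane. The proofs rest on a minimum principle for $\Delta[(u-\psi)^{2/3}]$. As an application, the deflection of a plate can be approximated in the interior on adaptive meshes with $N$ triangles at the rate $N^{-s}$ for every $s<3/2$.
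\end{abstract}
\maketitle

\section{Introduction}\label{sec:Intro}
Let $\O$ be a bounded domain in $\R^n$ with $n\geq2$, let $f\in L_2(\O)$, and let $\psi\in C(\bar\O)\cap C^4(\O)$ be negative on $\p\O$. We consider
\begin{equation}\label{eq:Obstacle}
 u=\argmin_{z\in K}\int_\O\Big(\frac12|D^2z|^2-fz\Big)dx,\qquad K=\{z\in H^2_0(\O):\,z\geq\psi\}.
\end{equation}
For $n=2$ this is the deflection of a clamped Kirchhoff plate above the obstacle $\psi$. In terms of the gap $v=u-\psi$ and the effective load $g=f-\Delta^2\psi$, the optimality conditions read
\begin{equation}\label{eq:System}
 v\geq0,\qquad \Delta^2v=g+\lambda,\qquad\lambda\geq0,\qquad \mathrm{supp}\,\lambda\subset\{v=0\},
\end{equation}
where the measure $\lambda$ is the Lagrange multiplier. The coincidence set, its complement and the free boundary are
$$\cC=\{v=0\},\qquad\cN=\{v>0\},\qquad\Gamma=\O\cap\p\cN.$$
Throughout the paper we assume that
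\begin{equation}\label{eq:Sign}
 \text{$g$ is locally H\"older continuous and $g\leq0$.}
\end{equation}

\begin{remark}
Condition \eqref{eq:Sign} holds for a flat or quadratic obstacle and a smooth load that is zero or directed towards the obstacle. Some such condition is needed. If $f=0$ and $\psi\leq0$, then $u=0$, so every compact subset of $\O$ is the coincidence set for some smooth obstacle.
\end{remark}

\begin{remark}
Our arguments are local and only use \eqref{eq:System}--\eqref{eq:Sign}. They therefore apply to other boundary conditions. For $n\leq3$ they also apply to the state constrained control problem of minimizing $\|y-y_d\|_{L_2}^2+\beta\|\Delta y\|_{L_2}^2$ subject to $y\geq\psi$, if the data are smooth and $y_d\leq\psi+\beta\Delta^2\psi$.
\end{remark}

For the second order obstacle problem, the finiteness of the measure of the free boundary and its regularity are classical (cf. \cite{BK,Caf77,Caf81}). The proofs use the maximum principle, which fails for $\Delta^2$, and much less is known about \eqref{eq:Obstacle} (cf. the survey \cite{DH}). Frehse \cite{Fr71,Fr73} proved the interior estimates that give
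\begin{equation}\label{eq:Frehse}
 v\in H^3_{loc}(\O)\cap C^{1,1}_{loc}(\O).
\end{equation}
Caffarelli and Friedman \cite{CF} showed for $n=2$ that $u\in C^2$, and that $\Gamma$ is contained in a $C^1$ curve near the points where $\Delta v>0$. The closest earlier work is that of Aleksanyan \cite{Al}. She proved for $g=0$ that $\Gamma$ is $C^{1,\alpha}$ if $v$ is close to a one dimensional solution and $\cN$ is assumed to be a non-tangentially accessible domain. We know of no earlier bound on the size of $\Gamma$, not even that it has Lebesgue measure zero.

These questions also govern the numerical analysis of \eqref{eq:Obstacle}. The adaptive $C^0$ interior penalty computations of Brenner, Gedicke, Sung and Zhang \cite{BGSZ} exhibit two dimensional coincidence sets with fairly smooth boundaries as well as one dimensional coincidence sets. Their cubic method refines strongly along $\Gamma$ and converges much faster than \eqref{eq:Frehse} predicts. Their first two examples satisfy \eqref{eq:Sign}.

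We prove the following in every dimension, with no assumption on $\cC$ or $\cN$.
\begin{itemize}
\item[(i)] We have $\sup_{B_r(x)}v\geq c_0r^3$ for small $r$, locally uniformly in $x\in\Gamma$ (Theorem~\ref{thm:ND}).
\item[(ii)] $\Gamma$ is rectifiable, and its Hausdorff measure $\Hn(\Gamma)$ is locally finite (Theorem~\ref{thm:Measure}).
\item[(iii)] At $\Hn$-almost every point of $\Gamma$, either $\Gamma$ is locally a $C^{1,\alpha}$ hypersurface bounding $\cC$, or $\cC$ is tangent to a hyperplane (Theorem~\ref{thm:AE}).
\end{itemize}
For $n=2$ we deduce the interior adaptive approximation rate $N^{-s}$ for all $s<3/2$ (Theorem~\ref{thm:Rate}).

Two facts replace the maximum principle. First, $v/(R^2-|x-a|^2)$ is subharmonic in every ball $B_R(a)\Subset\O$. Second, $\Delta(v^{2/3})$ is a supersolution of a second order equation in $\cN$. The first comes from the known factorization of $\Delta^2$ in hyperbolic geometry. One of its consequences, \eqref{eq:Modica} below, resembles the pointwise inequalities known for positive entire solutions of fourth order equations (cf. \cite{NNP}). The linearization in Section~\ref{sec:Regularity} is in the spirit of \cite{Al}, with (i) in place of the hypothesis on $\cN$.

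We treat the subharmonic quotient in Section~\ref{sec:Quotient} and nondegeneracy in Section~\ref{sec:ND}. The size and the regularity of $\Gamma$ are the subjects of Section~\ref{sec:Measure} and Section~\ref{sec:Regularity}. Section~\ref{sec:Adaptive} contains the application to adaptive approximation, and Section~\ref{sec:Conclusions} lists what remains open.

\section{A Subharmonic Quotient}\label{sec:Quotient}
By a \emph{solution} in an open set $\cO$ we mean a function $v$ that satisfies \eqref{eq:System}--\eqref{eq:Frehse} in $\cO$. This class is invariant under $v\mapsto t\,v(x_0+s\,\cdot)$ for $s,t>0$. We write $\avg$ for mean values, $E$ for the fundamental solution of $\Delta^2$, and
$$\Theta(\nu,x)=\limsup_{r\to0}r^{1-n}\nu(B_r(x))$$
for the upper density of a measure $\nu$. In this section the constants $c$ and $C$ depend only on $n$ unless indicated.

The function $w=\Delta v$ is the sum of a subharmonic function and a continuous one. We always use its upper semicontinuous representative. Then
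\begin{align}
 \avg_{\p B_s(x)}w&=w(x)+c_n\int_0^st^{1-n}(g+\lambda)(B_t(x))\,dt,\label{eq:Meanw}\\
 \avg_{\p B_s(x)}v&=v(x)+s^2\int_0^1\kappa(t)\,\avg_{\p B_{ts}(x)}w\,dt,\label{eq:Meanv}
\end{align}
where $\kappa>0$ depends only on $n$ and has integral $1/(2n)$. It follows that every point is a Lebesgue point of $w$ and that $w\geq0$ on $\cC$ (cf. \cite{CF}).

For a ball $B=B_R(a)$ we define
$$\ell=\frac{R^2-|x-a|^2}{2R},\qquad S_B=\Delta\Big(\frac v\ell\Big),\qquad
\cL_B=\ell\Delta+4\nabla\ell\cdot\nabla-\frac{2n+4}{R}.$$
Since $D^2\ell=-I/R$ and $|\nabla\ell|^2=1-2\ell/R$, the product rule gives
\begin{align}
 \ell^3S_B&=\ell^2w-2\ell\,\nabla\ell\cdot\nabla v+\big(2|\nabla\ell|^2+n\ell/R\big)v,\label{eq:S}\\
 \cL_BS_B&=\Delta^2v=g+\lambda.\label{eq:LS}
\end{align}

\begin{theorem}\label{thm:Quotient}
If $v$ is a solution in a neighborhood of $\bar B$, then $S_B\geq0$ in $B$.
\end{theorem}
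\begin{proof}
Let $S=S_B$ and $S^-=\max(-S,0)$. Since $v$ is nonnegative and $C^{1,1}$ near $\bar B$, we have $|\nabla v|^2\leq C_vv$ in $B$. Hence $S^-\leq C_v/\ell$ by \eqref{eq:S}. Moreover $S$ is locally bounded and locally in $H^1$, and \eqref{eq:LS} can be written as
$$\mathrm{div}(\ell^4\nabla S)-\frac{2n+4}R\,\ell^3S=\ell^3(g+\lambda).$$
Let $\zeta$ be a cutoff function with $\zeta=0$ for $\ell\leq\eps$, $\zeta=1$ for $\ell\geq2\eps$ and $|\nabla\zeta|\leq C/\eps$. We test the equation with mollifications of $\zeta^2S^-$. They are uniformly bounded and converge in $H^1$. They tend to $0$ at every point of $\cC$, because such a point is a Lebesgue point of $S$ with value $w/\ell\geq0$. So the contribution of $\lambda$ vanishes in the limit. Since $g\leq0$, we obtain
$$\frac{2n+4}R\int\ell^3\zeta^2(S^-)^2\,dx\leq\int\ell^4(S^-)^2|\nabla\zeta|^2\,dx=O(\eps).$$
Now let $\eps\to0$.
\end{proof}

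\begin{lemma}\label{lem:Modica}
Let $v$ be a solution near $\bar B_{2R}(x)$ with $v(x)>0$. Then at $x$ we have
\begin{equation}\label{eq:Modica}
 w\geq\frac{|\nabla v|^2}{2v}-C\Big(\frac{|\nabla v|}R+\frac v{R^2}\Big)\geq\frac{2|\nabla v|^2}{5v}-C'\frac v{R^2}.
\end{equation}
\end{lemma}
\begin{proof}
Given $t\in(0,R/2]$, choose a ball of radius $R$ for which $\ell(x)=t$ and $\nabla\ell\cdot\nabla v=|\nabla\ell||\nabla v|$ at $x$. Since $1-2t/R\leq|\nabla\ell|\leq1$, Theorem~\ref{thm:Quotient} and \eqref{eq:S} give
$$w\geq\frac{2|\nabla v|}t-\frac{2v}{t^2}-\frac{4|\nabla v|}R-\frac{nv}{Rt}.$$
The choice $t=\min(2v/|\nabla v|,R/2)$ yields the first inequality. The second follows from Young's inequality.
\end{proof}

We also need a quantitative form of \eqref{eq:Frehse}, and Taylor expansions at points of $\cC$. Both come from the potential representation used in \cite{CF}.

\begin{lemma}\label{lem:Bounds}
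Let $v$ be a solution in $B_1$ and $0<\vartheta<1$. Then $\sup_{B_\vartheta}v\leq C_\vartheta\|v\|_{L_1(B_1)}$ and
$$\|D^2v\|_{L_\infty(B_\vartheta)}+\|\nabla\sqrt v\|_{L_\infty(B_\vartheta)}^2\leq C_\vartheta\big(\|v\|_{L_1(B_1)}+\|g\|_{L_\infty(B_1)}\big).$$
\end{lemma}
\begin{proof}
Let $B'=B_{(1+\vartheta)/2}$. By \eqref{eq:Modica} we have $\Delta v\geq-C_\vartheta v$ in $B'$. The first estimate is thus the local bound for subsolutions.

For the second, normalize the sum of norms on the right to $1$. Testing \eqref{eq:System} with a cutoff function gives $\lambda(B')\leq C_\vartheta$. Hence $v=b+E*(\chi_{B'}(g+\lambda))$, where $b$ is biharmonic and bounded in $L_1(B')$. The lower bound for $w$ now gives $(-\Delta E)*(\chi_{B'}\lambda)\leq C_\vartheta$ in $B_\vartheta$. Since $|D^2E|\leq C(C-\Delta E)$ in $B_2$, this bounds $D^2v$. The bound for $\nabla\sqrt v$ then follows from \eqref{eq:Modica}.
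\end{proof}

Let $\gamma$ be a bound for $|g|$ and let $x\in\cC$. By \eqref{eq:Meanw}, the function
$$m(x,s)=\avg_{\p B_s(x)}w+\gamma s^2$$
is nonnegative and nondecreasing in $s$. From \eqref{eq:Meanv} and Lemma~\ref{lem:Bounds} we obtain
\begin{equation}\label{eq:m}
 \sup_{B_{s/2}(x)}v\leq Cs^2m(x,s),\qquad\avg_{\p B_{2s}(x)}v\geq cs^2m(x,s)-C\gamma s^4.
\end{equation}

\begin{lemma}\label{lem:Taylor}
For every $x_0\in\cC$ there is a positive semidefinite matrix $A=A(x_0)$ with trace $w(x_0)$ such that $v(x_0+x)=\frac12x\cdot Ax+o(|x|^2)$. Moreover
\begin{equation}\label{eq:Even}
 \limsup_{r\to0}r^{-3}\avg_{B_r}\big|v(x_0+x)+v(x_0-x)-x\cdot Ax\big|\leq C\,\Theta(\lambda,x_0).
\end{equation}
\end{lemma}
\begin{proof}
Let $x_0=0$ and let $\lambda_0$ be the restriction of $\lambda$ to a small ball around $0$. Then $v-E*\lambda_0$ is $C^4$ near $0$. Since $w(0)$ is finite, so is $\int_0^1t^{1-n}\lambda_0(B_t)\,dt$. In particular $E$, $\nabla E$ and $D^2E$ are $\lambda_0$-integrable.

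Let $\tilde E(x,\xi)$ be $E(x-\xi)$ minus its second order Taylor polynomial at $x=0$. It is homogeneous of degree $4-n$, also for $n=2$ and $n=4$. For $|x|\leq r\leq|\xi|/2$ we have
$$|\tilde E(x,\xi)|\leq Cr^3|\xi|^{1-n},\qquad|\tilde E(x,\xi)+\tilde E(-x,\xi)|\leq Cr^4|\xi|^{-n},$$
and for $|\xi|\leq2r$ we have
$$\avg_{B_r}|\tilde E(\cdot,\xi)|\leq Cr^2\int_{|\xi|}^{4r}t^{1-n}\,dt.$$
Integration against $\lambda_0$ and dominated convergence give $\avg_{B_r}|v-p|=o(r^2)$ for a quadratic polynomial $p$. Since $0\leq v\leq C_v|x|^2$ and $v\in C^{1,1}$, the polynomial $p$ is homogeneous and nonnegative, and the expansion is uniform. The trace is determined by \eqref{eq:Meanv}.

Given $\delta>0$, we can choose the small ball so that $\lambda_0(B_t)\leq(\Theta(\lambda,0)+\delta)t^{n-1}$ for all $t$. The second and third kernel estimates then give \eqref{eq:Even}.
\end{proof}

\section{Nondegeneracy Estimates}\label{sec:ND}
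After a translation and a dilation we may assume that $v$ is a solution near $\bar B_6$. In $\cN$ the function $v$ is $C^4$. There we set
$$U=v^{2/3},\qquad\cM=\Delta+2\,\nabla\log U\cdot\nabla.$$

\begin{lemma}\label{lem:Identity}
Let $Q=D^2U-\nabla U\otimes\nabla U/(2U)$. Then in $\cN$ we have
\begin{equation}\label{eq:Identity}
 2U\cM(\Delta U)=\tfrac43U^{1/2}\Delta^2v-(\mathrm{tr}\,Q)^2-2|Q|^2\leq0.
\end{equation}
\end{lemma}
\begin{proof}
With $G=\Delta U$ we have $\frac43\Delta v=2U^{1/2}G+U^{-1/2}|\nabla U|^2$, and
\begin{align*}
 U^{1/2}\Delta(2U^{1/2}G)&=2U\Delta G+2\nabla U\cdot\nabla G+G^2-\frac{G|\nabla U|^2}{2U},\\
 U^{1/2}\Delta(U^{-1/2}|\nabla U|^2)&=2\nabla U\cdot\nabla G+2|D^2U|^2-\frac{2\nabla U\cdot D^2U\,\nabla U}U\\
 &\qquad-\frac{G|\nabla U|^2}{2U}+\frac{3|\nabla U|^4}{4U^2}.
\end{align*}
The sum of the right-hand sides is $2U\cM G+(\mathrm{tr}\,Q)^2+2|Q|^2$. Finally $\Delta^2v=g\leq0$ in $\cN$.
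\end{proof}

We draw two consequences from \eqref{eq:Modica} with $R=1$. Since
\begin{equation}\label{eq:Uv}
 \Delta U=\frac23v^{-1/3}\Big(w-\frac{|\nabla v|^2}{3v}\Big),\qquad\frac{|\nabla U|^2}U=\frac49v^{-1/3}\frac{|\nabla v|^2}v,
\end{equation}
there is a constant $\Lambda=\Lambda(n)\geq1$ such that
\begin{equation}\label{eq:P}
 P:=\Delta U+\Lambda U\geq\frac{|\nabla U|^2}{10\,U}+U\qquad\text{in }\cN\cap B_4.
\end{equation}
Next let $B=B_R(a)\subset B_4$. By \eqref{eq:S} and \eqref{eq:Modica},
$$\ell^3S_B\geq\big(n\ell/R-\tfrac12|\nabla\ell|^2-C\ell^2\big)v.$$
In $\bar B_{R/2}(a)$ we have $n\ell/R\geq3/4$ and $|\nabla\ell|^2\leq1/4$. Hence there is an $R_0=R_0(n)\leq1/8$ such that, for $R=R_0$,
\begin{equation}\label{eq:Center}
 \ell^3S_B\geq v/2\qquad\text{in }\cN\cap\bar B_{R/2}(a).
\end{equation}

Our aim is a positive lower bound for $P$. We first treat the points where
$$Z=U/P\in(0,1]$$
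is not small.

\begin{lemma}\label{lem:Seed}
For every $Z_0>0$ we have
$$\inf\{U(x):\,x\in\cN\cap\bar B_2,\ Z(x)\geq Z_0\}>0.$$
\end{lemma}
\begin{proof}
In this proof the constants depend only on $n$ and $Z_0$. Let $x_0$ be a point in the set above. By \eqref{eq:Uv} and \eqref{eq:P} we have $w\leq9v^{1/3}P$, so $w(x_0)\leq9v(x_0)/Z_0$. Let $B=B_{R_0}(x_0)$ and
$$\hat U=U/U(x_0),\qquad\hat S=S_B/v(x_0),\qquad\cL=\Delta+4\nabla\log\ell\cdot\nabla.$$
Since $\nabla\ell(x_0)=0$, formula \eqref{eq:S} gives $\hat S(x_0)\leq C_1$. In $\cN\cap B_{R_0/2}(x_0)$ the coefficients of $\cL$ are bounded, and
$$\hat S\geq c\,\hat U^{3/2},\qquad\cL\hat S\leq C\hat S,\qquad\cL\hat U\geq-C\hat U.$$
These follow from \eqref{eq:Center}, from \eqref{eq:LS}, and from \eqref{eq:P} with Young's inequality, respectively.

Define $\Psi=\big(\hat U-\frac14-\hat S/(4C_1)\big)_+$ in $\cN$ and $\Psi=0$ on $\cC$. Then $\Psi(x_0)\geq1/2$, and $\Psi$ vanishes in a neighborhood of $\cC$. Where $\Psi>0$ we have $c\,\hat U^{3/2}\leq\hat S\leq4C_1\hat U$, and therefore $\hat U+\hat S\leq C$. It follows that $0\leq\Psi\leq C$ and $\cL\Psi\geq-C$ weakly in $B_{R_0/2}(x_0)$. The local bound for subsolutions \cite[Theorem~8.17]{GT} gives
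$$\tfrac12\leq\Psi(x_0)\leq C\big(\avg_{B_s(x_0)}\Psi^2\big)^{1/2}+Cs^2\qquad\text{for }s\leq R_0/4.$$
Fixing a small $s$, we find $|\{\Psi>0\}|\geq c$. Hence
$$|\{x\in B_3:\,0<U(x)\leq C\,U(x_0)\}|\geq c.$$
But $|\{x\in B_3:0<U(x)\leq t\}|\to0$ as $t\to0$. So $U(x_0)$ is bounded below independently of $x_0$.
\end{proof}

\begin{theorem}\label{thm:ND}
There are positive constants $c_1$ and $c_0$, depending on $v$, such that $P\geq c_1$ in $\cN\cap B_1$ and
\begin{equation}\label{eq:ND}
 \sup_{B_r(x)}v\geq c_0r^3\qquad\forall\,x\in\bar\cN\cap B_{1/2},\ 0<r\leq1/2.
\end{equation}
\end{theorem}
\begin{proof}
We work in $\cN\cap\bar B_2$. By \eqref{eq:P} we have $\cM U=\Delta U+2|\nabla U|^2/U\leq21P$. Lemma~\ref{lem:Identity} therefore gives $\cM P\leq21\Lambda P$, and so $\cM\log P\leq21\Lambda$. Furthermore
$$\cM\log U=Z^{-1}-\Lambda+|\nabla\log U|^2,\qquad|\nabla\log U|^2\leq10Z^{-1}.$$
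We use $\cM e^\phi=e^\phi(\cM\phi+|\nabla\phi|^2)$ and set $\eta=1-|x|^2/2$. This gives
$$\cM\sqrt Z\geq\frac1{2\sqrt Z}-11\Lambda\sqrt Z,\qquad\cM U^{-1/2}\leq\frac\Lambda2U^{-1/2},\qquad\cM\eta\geq-\frac{n+13}{\sqrt Z}.$$

Let $A_0=4(n+14+42\Lambda)$ and $Z_0=A_0^{-2}$. Then $\cM\sqrt Z\geq1/(4\sqrt Z)$ where $Z\leq Z_0$. By Lemma~\ref{lem:Seed} there is an $\eps>0$ such that $P\geq U\geq2\eps$ where $Z\geq Z_0$. For $\delta>0$ consider
$$\Xi=P+\delta U^{-1/2}-\eps\big(\eta+A_0\sqrt Z\big)\qquad\text{on }\{x\in\cN\cap\bar B_2:\,Z(x)\leq Z_0\}.$$
On this set $\eta+A_0\sqrt Z$ is at most $2$, and it is at most $0$ on $\p B_2$. Hence $\Xi>0$ where $Z=Z_0$ or $|x|=2$, and $\Xi\to+\infty$ at $\cC$.

If $\Xi$ took a negative value, it would therefore have a negative interior minimum. At that point $P+\delta U^{-1/2}\leq2\eps$, and
$$0\leq\cM\Xi\leq42\Lambda\eps-\eps\,\frac{A_0/4-n-13}{\sqrt Z}<0.$$
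This contradiction shows that $\Xi\geq0$. Letting $\delta\to0$, we conclude that $P\geq\eps/2=:c_1$ in $\cN\cap B_1$.

It suffices to prove \eqref{eq:ND} for $x\in\cN$, and we may assume that $U\leq c_1/(2\Lambda)$ in $B_r(x)$. Then $U-c_1|\cdot-\,x|^2/(4n)$ is subharmonic in $\cN\cap B_r(x)$, positive at $x$ and nonpositive on $\Gamma$. Hence $\sup_{\p B_r(x)}U\geq c_1r^2/(4n)$.
\end{proof}

\begin{remark}
The solutions $(x_n)_+^3+\eps(-x_n)_+^3$ show that the exponent in \eqref{eq:ND} is sharp. They also show that $c_0$ cannot be bounded below in terms of $\sup v$.
\end{remark}

Estimate \eqref{eq:ND} says nothing at points where $v$ grows quadratically. For these we need a strict form of Theorem~\ref{thm:Quotient}.

\begin{lemma}\label{lem:Strict}
There are $\eps_1,\eps_2>0$, depending on $v$, such that for every ball $B=B_{R_0}(a)\subset B_1$ we have $S_B\geq\eps_2$ in $D=\{x\in B:\,v>\eps_1\ell^3\}$.
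\end{lemma}
\begin{proof}
By \eqref{eq:Uv} and Theorem~\ref{thm:ND}, we have in $\cN\cap B_1$
$$w\geq\frac{|\nabla v|^2}{3v}+\frac32c_1v^{1/3}-\frac32\Lambda v.$$
Together with \eqref{eq:S} this gives $\ell^3S_B\geq\frac32c_1\ell^2v^{1/3}-(1+2\Lambda)v$. We fix $\eps_1$ so small that this implies $S_B\geq\eps_1$ where $v=\eps_1\ell^3$. By \eqref{eq:Center}, we also have $S_B\geq\eps_1/2$ in $D\cap\bar B_{R_0/2}(a)$.

In the rest of $D$ we have $|\nabla\ell|^2\geq1/4$. There $\phi=\frac12\eps_1\exp(4n\ell/R_0-2n)$ satisfies $\phi\leq\eps_1/2$ and $\cL_B\phi\geq0$. Moreover $\cL_BS_B\leq0$ and
$$\cL_B(1/\ell)=-2|\nabla\ell|^2/\ell^2-(n+4)/(R_0\ell)<0.$$
For $\delta>0$ the function $S_B+\delta/\ell-\phi$ tends to $+\infty$ at $\p B$, by Theorem~\ref{thm:Quotient}. It is nonnegative on the remaining boundary of $D\setminus\bar B_{R_0/2}(a)$. Since the zeroth order coefficient of $\cL_B$ is negative, it has no negative interior minimum. Hence $S_B\geq\phi\geq\frac12\eps_1e^{-2n}$ there.
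\end{proof}

\section{Measure Estimates for the Free Boundary}\label{sec:Measure}
We keep the normalization of Section~\ref{sec:ND}, and constants may now depend on $v$. By a covering argument it suffices to study $\Gamma\cap B_{1/2}$.

The function $\sqrt v$ is Lipschitz by Lemma~\ref{lem:Bounds}. In $\cN$ we have $2\sqrt v\,\Delta\sqrt v=w-|\nabla v|^2/(2v)$, so \eqref{eq:Modica} gives $\Delta\sqrt v\geq-C_0$ in $\cN\cap B_4$. The same inequality holds in $B_4$ for $(\sqrt v-t)_+$ with $t>0$, and hence for $\sqrt v$. Thus
$$\sigma=\Delta\sqrt v+C_0\,dx$$
is a finite nonnegative measure on $B_1$, and
\begin{equation}\label{eq:sigma}
 \avg_{\p B_s(x)}\sqrt v-\avg_{\p B_r(x)}\sqrt v\leq c_n\int_r^st^{1-n}\sigma(B_t(x))\,dt\qquad(r<s).
\end{equation}

We use the standard density theorems \cite[Chapter~6]{Ma}. We also use two results on the Riesz transform, whose kernel is $x/|x|^n$.
\begin{itemize}
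\item[(R1)] Let $\nu$ be a finite measure with compact support and let $\nu(F)>0$. Suppose that at each $x\in F$ both $r^{1-n}\nu(B_r(x))$ and the truncated Riesz transforms of $\nu$ are bounded in $r$. Then there is a set $F_0\subset F$ with $\nu(F_0)>0$ such that the Riesz transform is bounded on $L_2(\nu|_{F_0})$. This consequence of the $Tb$ theorem of Nazarov, Treil and Volberg is stated in \cite{AHM}.
\item[(R2)] If $\Hn(F)<\infty$ and the Riesz transform is bounded on $L_2(\Hn|_F)$, then $F$ is $(n-1)$-rectifiable \cite{NTV}.
\end{itemize}

\begin{theorem}\label{thm:Measure}
The free boundary of a solution is $(n-1)$-rectifiable and has locally finite $\Hn$ measure.
\end{theorem}
\begin{proof}
We split $\Gamma\cap B_{1/2}$ into $\Gamma_0$, $\Gamma_1$ and $\Gamma_2$, where the matrix $A(x_0)$ of Lemma~\ref{lem:Taylor} has rank $0$, rank $1$ and rank at least $2$. The tangent cone of $\cC$ at $x_0$ lies in $\ker A(x_0)$. By the cone criterion \cite[Lemma~15.13]{Ma}, $\Gamma_1$ is $(n-1)$-rectifiable and $\Gamma_2$ is $(n-2)$-rectifiable (countable if $n=2$). In particular $\Hn(\Gamma_2)=0$. We claim that
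\begin{equation}\label{eq:Density}
 \Theta(\lambda+\sigma,x_0)\geq c>0\qquad\forall\,x_0\in\Gamma_0\cup\Gamma_1.
\end{equation}
This implies $\Hn(\Gamma\cap B_{1/2})\leq C(\lambda+\sigma)(B_1)<\infty$.

If $x_0\in\Gamma_0$, then $w(x_0)=0$. So \eqref{eq:ND}, \eqref{eq:m} and \eqref{eq:Meanw} give
\begin{equation}\label{eq:Cubic}
 c_0\leq\limsup_{r\to0}r^{-3}\sup_{B_r(x_0)}v\leq C\,\Theta(\lambda,x_0).
\end{equation}

If $x_0\in\Gamma_1$, choose coordinates in which $x_0$ is the origin and $x\cdot Ax=ax_n^2$ with $a>0$. Lemma~\ref{lem:Taylor} and \eqref{eq:sigma} give $\Theta(\sigma,x_0)\geq c\sqrt a$. Let $\ell$ be the weight of the ball $B_{R_0}(R_0e_n)$, and let $H\phi=\ell^3\Delta(\phi/\ell)$. For small $r$ we have on $B_{r/4}(re_n)$
$$\ell=x_n+O(r^2),\qquad\nabla\ell=e_n+O(r),\qquad v(\pm x)\geq ar^2/8>\eps_1\ell^3.$$
We apply Lemma~\ref{lem:Strict} to the two balls $B_{R_0}(\pm R_0e_n)$. It shows that $\tilde v(x)=v(x)+v(-x)$ satisfies $H\tilde v\geq cr^3$ on $B_{r/4}(re_n)$. On the other hand $|H(x_n^2)|\leq Cr^3$ there, by \eqref{eq:S}. We integrate $H(\tilde v-ax_n^2)$ against a smooth bump function of unit mass on this ball and move the derivatives to the bump. This gives
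$$cr^3\leq Car^3+C\avg_{B_{2r}}|\tilde v-ax_n^2|.$$
By \eqref{eq:Even} we have $c\leq Ca+C\,\Theta(\lambda,x_0)$, which completes the proof of \eqref{eq:Density}.

It remains to show that $\Gamma_0$ is rectifiable. The set where $\Theta(\lambda,\cdot)=\infty$ is $\Hn$-null. Let $\Gamma_0'$ be its complement in $\Gamma_0$. By \eqref{eq:Cubic}, the measures $\lambda$ and $\Hn$ are mutually absolutely continuous on $\Gamma_0'$. Let $x\in\Gamma_0'$ and let $\phi_r$ be a radial mollifier supported in $B_r$. Then
$$|\nabla(w*\phi_r)(x)|\leq Cr^{-3}\sup_{B_r(x)}v,$$
which is bounded as $r\to0$ by \eqref{eq:Cubic}. In $B_{3/4}$, the field $\nabla w$ is a multiple of the Riesz transform of $\lambda|_{B_1}$ plus a bounded function. The mollified and the truncated Riesz transforms at $x$ differ by at most $Cr^{1-n}\lambda(B_r(x))$. So (R1) applies to every subset of $\Gamma_0'$ of positive measure. We shrink the resulting set $F_0$ so that $d\lambda/d\Hn$ is bounded above and below on it. Then $F_0$ is rectifiable by (R2). Hence $\Gamma_0'$ has no purely unrectifiable part of positive measure.
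\end{proof}

For the application to approximation we need to count balls of a fixed radius.

\begin{theorem}\label{thm:Cover}
For $0<r\leq1/2$, each compact subset of $\Gamma$ can be covered by $Cr^{1-n}\log(1/r)$ balls of radius $r$.
\end{theorem}
\begin{proof}
Let $\delta$ and the dyadic number $\rho_0$ be small constants, and let $r<\rho_0$ be dyadic. For $x\in\Gamma\cap B_{1/2}$, let $\rho(x)$ be the smallest dyadic $\rho\in[r,\rho_0)$ with $\lambda(B_\rho(x))\geq\delta\rho^{n-1}$. If there is none, let $\rho(x)=\rho_0$. Since $\lambda(B_1)<\infty$, the set $\{\rho(x)=\rho\}$ is a union of $C\rho^{1-n}$ sets $F$ of diameter at most $\rho/100$. There are $O(\log(1/r))$ values of $\rho$. So it suffices to show that a $4r$-separated subset of $F$ has at most $C(\rho/r)^{n-1}$ points. We may assume $r\leq\rho/200$.

Let $x\in F$ and $M=m(x,\rho/2)$. By \eqref{eq:ND} and \eqref{eq:m} we have $M\geq c\rho$. Since $\lambda(B_t(x))\leq C\delta t^{n-1}$ for $r\leq t\leq\rho/2$, formula \eqref{eq:Meanw} gives
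$$m(x,r)\geq M-C\delta\rho-\gamma\rho^2\geq M/2$$
if $\delta$ and $\rho_0$ are small enough. By \eqref{eq:m} and Lemma~\ref{lem:Bounds}, $\sqrt v$ has Lipschitz constant $C\sqrt M$ in $B_{\rho/8}(x)$. Testing with a cutoff function, we get
$$\sigma(B_{\rho/16}(x))\leq C\sqrt M\rho^{n-1}.$$

By \eqref{eq:m} we also have $\avg_{\p B_{2r}(x)}v\geq cMr^2$. In view of the Lipschitz bound, the mean of $\sqrt v$ is therefore at least $c\sqrt Mr$ on $\p B_{2r}(x)$, and at most $C\sqrt M\vartheta r$ on $\p B_{\vartheta r}(x)$. For a small fixed $\vartheta$, inequality \eqref{eq:sigma} yields
$$\sigma(B_{2r}(x))\geq c\sqrt Mr^{n-1}\geq c'(r/\rho)^{n-1}\sigma(B_{\rho/16}(x)).$$
The balls of radius $2r$ around the points of a $4r$-separated subset of $F$ are disjoint, and their union lies in $B_{\rho/16}(x)$ for every $x\in F$. Each ball thus carries at least the fraction $c'(r/\rho)^{n-1}$ of the positive $\sigma$-measure of the union.
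\end{proof}

\section{Regularity of the Free Boundary}\label{sec:Regularity}
Given $c_0>0$, let $\mathcal S$ be the class of solutions in $B_1$ such that $0\in\Gamma$ and $\sup_{B_r(x)}v\geq c_0r^3$ whenever $x\in\bar\cN$ and $B_r(x)\subset B_1$. An affine function $L$ is \emph{admissible} if $1/2\leq|\nabla L|\leq2$ and $|L(0)|\leq1$. We say that $v$ is \emph{$\eps$-close} to $L$ if
$$\|v-L_+^3\|_{L_2(B_1)}\leq\eps\qquad\text{and}\qquad\|g\|_{L_\infty(B_1)}\leq\eps.$$

Let $v\in\mathcal S$ be $\eps$-close to an admissible $L$, with $\eps$ small, and let $\tau=2/(3n+6)$. By Lemma~\ref{lem:Bounds}, $v$ is uniformly Lipschitz in $B_{3/4}$. Hence $|v-L_+^3|\leq C\eps^{3\tau}$ there. Together with nondegeneracy, this shows that in $B_{1/2}$
\begin{equation}\label{eq:Strip}
 v>0\ \text{ where }L\geq C\eps^\tau,\qquad v=0\ \text{ where }L\leq-C\eps^\tau.
\end{equation}
In particular $|L(0)|\leq C\eps^\tau$.

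\begin{lemma}\label{lem:Improve}
Let $0<\alpha<1$. There are $s\in(0,1/4)$, $\eps_0>0$ and $C$, depending only on $n$, $\alpha$ and $c_0$, with the following property. If $v\in\mathcal S$ is $\eps$-close to an admissible $L$ and $\eps\leq\eps_0$, then there is an affine $L'$ such that $|L'-L|\leq C\eps$ in $B_1$ and $s^{-3}v(s\,\cdot)$ is $s^\alpha\eps$-close to $s^{-1}L'(s\,\cdot)$.
\end{lemma}
\begin{proof}
The function $L_+^3$ is a solution with zero load. Let $\lambda_L$ be its multiplier. Then
$$(v-L_+^3)(\lambda-\lambda_L)=-L_+^3\lambda-v\lambda_L\leq0.$$
So Caccioppoli's inequality holds for $v-L_+^3$, and $\|v-L_+^3\|_{H^2(B_{1/2})}\leq C_1\eps$.

Fix $\beta\in(\alpha,1)$. Suppose that $\|V\|_{H^2(B_{1/2})}\leq C_1$, that $V=0$ for $x_n<0$, and that $|\Delta^2V|\leq1$ for $x_n>0$. Then $V$ is clamped on $\{x_n=0\}$. The boundary $W^{4,p}$ estimates \cite{ADN} provide an affine function $q$, with $|q|\leq C_2$ in $B_1$, such that
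\begin{equation}\label{eq:ADN}
 |V-(x_n)_+^2q|\leq C_2|x|^{3+\beta}\qquad\text{in }B_{1/4}.
\end{equation}
We choose $s$ so that $C_2|B_1|^{1/2}s^\beta\leq s^\alpha/2$, and we take $C=2C_2$.

Suppose the lemma fails for sequences $v_j$, $L_j$ and $\eps_j\to0$. After passing to a subsequence and rotating, we have $L_j\to\theta x_n$ with $1/2\leq\theta\leq2$. Moreover $(v_j-(L_j)_+^3)/\eps_j$ converges to some $V$, weakly in $H^2(B_{1/2})$ and strongly in $L_2(B_{1/2})$. By \eqref{eq:Strip}, $V$ has the properties above.

Let $L_j'=L_j+\eps_jq/(3\theta^2)$. Then $((L_j')_+^3-(L_j)_+^3)/\eps_j\to(x_n)_+^2q$ uniformly. By \eqref{eq:ADN}, $L_j'$ satisfies the required $L_2$ estimate for large $j$. The rescaled load is bounded by $s\eps_j\leq s^\alpha\eps_j$. This is a contradiction.
\end{proof}

We call $x_0\in\Gamma$ \emph{regular} if near $x_0$ the set $\Gamma$ is a hypersurface of class $C^{1,\alpha}$ for every $\alpha<1$, with $\cC$ on one side and $\cN$ on the other. We call $x_0$ \emph{thin} if there is a hyperplane $\Pi$ through $x_0$ such that $\dist(x,\Pi)=o(|x-x_0|)$ as $x\to x_0$ in $\cC$.

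\begin{theorem}\label{thm:Flat}
Let $v$ be a solution and $x_0\in\Gamma$. Suppose that
$$r_j^{-3}v(x_0+r_j\,\cdot)\to\theta(x\cdot e)_+^3$$
locally uniformly, for some sequence $r_j\to0$, some $\theta>0$ and some unit vector $e$. Then $x_0$ is regular.
\end{theorem}
\begin{proof}
We may assume $\theta=1$. Fix $\alpha<1$, a small $\eps$, and a large $j$. By Theorem~\ref{thm:ND}, for all $y\in\Gamma$ near $x_0$ the function $r_j^{-3}v(y+r_j\,\cdot)$ belongs to $\mathcal S$, with $c_0$ independent of $j$, $y$ and $\eps$. It is also $\eps$-close to $x\cdot e$.

We iterate Lemma~\ref{lem:Improve}. The values at the origin of the affine functions remain small by \eqref{eq:Strip}, and their gradients change by at most $C\eps s^{k\alpha}$ in step $k$. So they remain admissible, and the gradients converge to a vector $\nu(y)$ with $|\nu(y)-e|\leq C\eps$.

By \eqref{eq:Strip}, for $|x-y|\leq r_j/2$ we have $x\in\cN$ or $x\in\cC$ according to the sign of $\nu(y)\cdot(x-y)$, whenever
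$$|\nu(y)\cdot(x-y)|>C\eps^\tau|x-y|\,(|x-y|/r_j)^{\alpha\tau}.$$
Hence near $x_0$ the set $\Gamma$ is a differentiable Lipschitz graph in the direction $e$. It separates $\cN$ from the interior of $\cC$, and $\nu(y)$ is normal to it at $y$.

For two points $y,y'\in\Gamma$, compare their approximations at a scale comparable to $|y-y'|$, on a ball where both affine functions are bounded away from zero. This gives $|\nu(y)-\nu(y')|\leq C|y-y'|^\alpha$. Finally, every such $y$ again satisfies the hypothesis of the theorem, so one neighborhood works for all $\alpha$.
\end{proof}

\begin{theorem}\label{thm:AE}
For every solution, $\Hn$-almost every point of $\Gamma$ is regular or thin. The coincidence set has locally finite perimeter, and $\Hn$-almost every point of its reduced boundary is regular. The regular points are open and dense in the boundary of the interior of $\cC$.
\end{theorem}
\begin{proof}
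We use the notation from the proof of Theorem~\ref{thm:Measure}. The points of $\Gamma_1\cup\Gamma_2$ are thin by Lemma~\ref{lem:Taylor}. The set $\Gamma_0'$ is rectifiable, and $\lambda$ and $\Hn$ are mutually absolutely continuous on it. So at almost every $x_0\in\Gamma_0'$ the measures $r^{1-n}\lambda(x_0+r\,\cdot)$ converge to $\theta\Hn|_\Pi$, for some $\theta\in(0,\infty)$ and some hyperplane $\Pi$. We may take $\Pi=\{x_n=0\}$.

By \eqref{eq:Cubic} and Lemma~\ref{lem:Bounds}, the functions $r^{-3}v(x_0+r\,\cdot)$ are precompact in $C^1_{loc}$ as $r\to0$. Every limit $v_*$ satisfies
$$0\leq v_*\leq C|x|^3,\qquad\Delta^2v_*=\theta\Hn|_\Pi.$$
It vanishes on $\Pi$ because $\lambda$ is supported in $\cC$. By Liouville's theorem, $p=v_*-\theta|x_n|^3/12$ is a homogeneous cubic polynomial. Since $p$ and $\nabla p$ vanish on $\Pi$, we have $p=x_n^2\,b\cdot x$ for some vector $b$. The nonnegativity of $v_*$ forces $b$ to be parallel to $e_n$. Thus
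$$v_*=\theta_+(x_n)_+^3+\theta_-(-x_n)_+^3,\qquad\theta_\pm\geq0,\quad\theta_++\theta_->0.$$
If $\theta_+\theta_-=0$ for some limit, then $x_0$ is regular by Theorem~\ref{thm:Flat}. Otherwise every limit is positive off $\Pi$, and $x_0$ is thin.

The boundary of $\cC$ is $\Gamma$, so $\cC$ has locally finite perimeter by Theorem~\ref{thm:Measure}. It has density $0$ at thin points, which therefore lie outside the reduced boundary. Finally, every ball centered on the boundary of the interior of $\cC$ meets both $\cC$ and $\cN$ in sets of positive measure. By the relative isoperimetric inequality it contains a part of the reduced boundary of positive $\Hn$ measure, and hence regular points.
\end{proof}

\section{Adaptive Approximation}\label{sec:Adaptive}
Let $n=2$, and let $f$ and $\psi$ be smooth in $\O$ with $f\leq\Delta^2\psi$. Let $D$ be a polygon with $\bar D\subset\O$. Let $\cT_0$ be a triangulation of $D$, labeled for newest vertex bisection as in \cite{BDD}. For a conforming refinement $\cT_h$, let $\Pi_h$ be the nodal interpolation operator for Lagrange elements of degree $k\geq4$. We use the norm of $C^0$ interior penalty methods (cf. \cite{BGSZ}),
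$$\|z\|_h^2=\sum_{T\in\cT_h}|z|_{H^2(T)}^2+\sum_e|e|^{-1}\big\|[\![\p z/\p n]\!]\big\|_{L_2(e)}^2,$$
where the second sum runs over the interior edges.

\begin{theorem}\label{thm:Rate}
For every $s<3/2$ there is a constant $C$ with the following property. For each $N\geq\#\cT_0$ there is a conforming refinement $\cT_h$ of $\cT_0$, with at most $N$ triangles, such that $\|u-\Pi_hu\|_h\leq CN^{-s}$.
\end{theorem}
\begin{proof}
Let $\eta(T)$ be the minimum of $|u-p|_{H^2(T)}$ over the polynomials $p$ of degree at most $4$. By scaling and the trace theorem, $\|u-\Pi_hu\|_h^2\leq C\sum_{T\in\cT_h}\eta(T)^2$. We claim that for $1/2<\tau<1$
\begin{equation}\label{eq:Sum}
 \sum_T\eta(T)^\tau<\infty,
\end{equation}
where the sum runs over all triangles that can be obtained from $\cT_0$ by bisection.

Assume this for the moment. We bisect the triangles with $\eta(T)>\eps$ and restore conformity, until no such triangle is left. By \eqref{eq:Sum}, at most $C\eps^{-\tau}$ triangles are marked. By the closure estimate of \cite{BDD}, the final mesh has at most $\#\cT_0+C\eps^{-\tau}$ triangles. Its error is therefore at most $C\eps^{1-\tau/2}$ for $\eps\leq1$. This is the rate $s=1/\tau-1/2$, which tends to $3/2$ as $\tau\to1/2$.

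To prove \eqref{eq:Sum}, let $\lambda_0$ be the restriction of $\lambda$ to a compact neighborhood of $\bar D$. Then $u-E*\lambda_0$ is smooth near $\bar D$. For $x\in\bar D$ and $t$ below a small constant $t_0$, set
$$\mu(x,t)=t^2+\int\frac{t^2}{(t+|x-\xi|)^2}\,d\lambda_0(\xi).$$
The distance from $E(\cdot-\xi)$ to the cubic polynomials, in the seminorm of $H^2(B_t(x))$, is at most $Ct^3/(t+|x-\xi|)^2$. Hence the distance from $u$ is at most $Ct\mu(x,t)$.

Let $T$ have diameter comparable to $h$, with $h$ small. Let $x\in T$, and let $t$ be a dyadic number comparable to $\min(h+\dist(T,\Gamma),t_0)$. Then
$$\eta(T)\leq Ch^4t^{-3}\mu(x,t).$$
If $t\leq Ch$, this is the previous bound. Otherwise $u=\psi$ or $\Delta^2u=f$ in a disc around $T$ of radius comparable to $t$, and interior estimates give $|D^5u|\leq Ct^{-3}\mu(x,t)$ on $T$.

Fix dyadic $h$ and $t$. By Theorem~\ref{thm:Cover}, the corresponding triangles lie in $Ct^{-1}\log(1/t)$ squares of a grid of width $t$. Each square meets at most $C(t/h)^2$ of them. On each square $\mu(\cdot,t)$ is constant up to a bounded factor, and the sum of these values over the grid is at most $C\log(1/t)$. By H\"older's inequality, these triangles contribute to \eqref{eq:Sum} at most
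$$Ch^{4\tau-2}t^{2-3\tau}t^{\tau-1}\log(1/t)\leq Ch^{2\tau-1}\log(1/h).$$
There are $O(\log(1/h))$ values of $t$ for each $h$, so the sum over all dyadic $h$ converges.
\end{proof}

\begin{remark}
The exponent $3/2$ is the one that the usual count predicts for bisection meshes when $D^3u$ jumps across a smooth curve. Theorem~\ref{thm:Rate} shows that every smaller exponent is attainable without knowing the shape of $\cC$. It concerns the existence of good meshes, not the performance of a particular adaptive algorithm.
\end{remark}

\section{Conclusions}\label{sec:Conclusions}
Under the condition $f\leq\Delta^2\psi$, the gap between the solution of the biharmonic obstacle problem and its obstacle obeys two second order principles, Theorem~\ref{thm:Quotient} and Lemma~\ref{lem:Identity}. In every dimension they lead to cubic nondegeneracy and to a rectifiable free boundary of locally finite measure. Almost every free boundary point is either regular or thin, which corresponds to the two kinds of coincidence sets computed in \cite{BGSZ}.

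Several questions remain open. We have only shown that the points which are neither regular nor thin form an $\Hn$-null set, and we do not know whether such points exist. We have not studied the higher regularity of $\Gamma$ at regular points, nor whether the logarithm in Theorem~\ref{thm:Cover} can be removed. The case $f>\Delta^2\psi$ is not covered, since the load then enters \eqref{eq:Identity} with the wrong sign.

\end{document}
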